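\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{con}[theorem]{Convention}
\numberwithin{equation}{subsection}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\O{\mathcal O}
\def\E{\breve E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Congruences between de Rham Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. Suppose two de Rham representations of $G_K$, of dimension at most $d$ and with Hodge--Tate weights in $[0,h]$, have characters congruent modulo $p^n$. We prove that the characters of their Weil--Deligne representations are congruent modulo $p^{n-c}$ on elements of non-negative degree. The constant $c$ is explicit, polynomial in $d$ and logarithmic in $h$. It does not depend on the coefficient field or on the extension over which the representations become semi-stable. In particular, a single congruence determines the inertial type. For the action of wild inertia, and hence for the Swan conductor, the required modulus is also independent of the weights. For example, two newforms of any weights and levels that are congruent modulo $p^{304}$ have the same Swan conductor at $p$.
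\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$ and absolute ramification index $e$. Let $G_K\supset I_K\supset P_K$ be its Galois, inertia and wild inertia groups. For a prime $l\neq p$, the group $P_K$ acts on an $l$-adic representation through a finite $p$-group, so this action can be read off modulo $l$. Therefore congruent $l$-adic representations have the same Swan conductor.

For $l=p$ the analogous invariants are not visible on the representation itself. Let $E/\Q_p$ be finite and let $V$ be a de Rham representation of $G_K$ over $E$. By \cite{Be}, $V$ becomes semi-stable over a finite extension $K'$. Fontaine \cite{Fo} attaches to $V$ a representation $\rho_V$ of $I_K$ with finite image, the \emph{inertial type}, which is trivial exactly when $V$ is semi-stable. If $k$ is finite, $\rho_V$ extends to the Weil group $W_K$. The construction inverts $p$, and it is not clear what remains of $\rho_V$ at finite level.

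The first result of this kind for arbitrary $e$ is due to Liu \cite{L1} (see also \cite{Bo}), in answer to a question of Katz. A Barsotti--Tate group $G$ with good reduction over $K'$ has good reduction over $K$ as soon as $G[p^c]$ has a finite flat model, for a constant $c$ depending on $K'$ and the height. Liu asked in \cite{L1} whether semi-stability can be detected at finite level for general weights, and on what the level depends. We consider the version of this question in which neither side is assumed semi-stable:

\emph{Does $V$ modulo $p^c$ determine the inertial type of $V$? If so, does $c$ have to depend on $K'$, on $E$, or on the Hodge--Tate weights?}

For a fixed $K'$ and weights in a fixed interval $[0,h]$, Liu \cite{L2} attached torsion filtered $(\varphi,N,\mathrm{Gal}(K'/K))$-modules to torsion representations, up to a power of $p$ depending on $K'$ and $h$. Moon \cite{Mo} used them to study Hodge and inertial types. These constructions use Kisin modules over $K'$. They give no uniform answer, because $K'$ is unbounded as $E$ varies, already for characters. They also give nothing when the weights are unbounded. The theory of de Rham families \cite{BC} likewise fixes an affinoid base and a range of weights.

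We work instead at a Gauss point of the Fargues--Fontaine curve. If $k=\mathbb F_q$, let $W_K^+\subset W_K$ consist of the elements inducing a non-negative power of geometric Frobenius. For $d,h\geq1$ put
\[
c_1(d)=d^3\bigl(\lceil\log_p((36q)^d\,eh)\rceil+6\bigr).
\]

\begin{theorem}[Main Theorem]\label{main}
Assume $k=\mathbb F_q$. Let $V_1,V_2$ be de Rham representations over $E$ of dimension at most $d$, with Hodge--Tate weights in $[0,h]$. Put $c=c_1(2d^2)$. Suppose that $n\geq c$ and $\tr(g|V_1)\equiv\tr(g|V_2)\bmod p^n$ for all $g\in G_K$. Then
\[
\tr\rho_{V_1}(w)\equiv\tr\rho_{V_2}(w)\bmod p^{n-c}\qquad\text{for all }w\in W_K^+.
\]
If $n>c+\log_p(2d)$, then $V_1$ and $V_2$ have isomorphic inertial types.
\end{theorem}

On wild inertia the weights play no role at all.

\begin{theorem}\label{wild}
Let $k$ be any perfect field, and put $c_0=4d^2(\lceil\log_p(81^de)\rceil+6)$. Let $V_1,V_2$ be de Rham representations over $E$ of dimension at most $d$, with arbitrary Hodge--Tate weights. If $\tr(g|V_1)\equiv\tr(g|V_2)\bmod p^{c_0}$ for all $g\in I_K$, then $\rho_{V_1}|_{P_K}\simeq\rho_{V_2}|_{P_K}$. In particular, $\rho_{V_1}$ and $\rho_{V_2}$ have the same Swan conductor.
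\end{theorem}

These theorems have the following consequences for modular forms and abelian varieties.

\begin{theorem}\label{forms}
Let $f,f'$ be newforms of any weights $\geq2$ and any levels, with coefficients in $\overline\Z_p$. Suppose $a_l(f)\equiv a_l(f')\bmod p^{304}$ for almost all primes $l$. Then the Langlands parameters of $f$ and $f'$ at $p$ have isomorphic restrictions to wild inertia.
\end{theorem}

\begin{theorem}\label{av}
Assume $k=\mathbb F_q$. Let $A,A'$ be abelian varieties of dimension $g$ over $K$, and put $n=c_1(8g^2)+\lceil\log_p(4gq^{4g})\rceil$, taking $h=1$. If $A[p^n]\simeq A'[p^n]$ over $K$, then $V_l(A)\simeq V_l(A')$ as $G_K$-modules for every $l\neq p$.
\end{theorem}

Most of the work goes into an integral comparison theorem. For an irrational $r>0$, let $H_r$ be the completed field of periods at the Gauss point of radius $r$ (\S2.1). Let $D$ be the space of $\rho_V$. A choice of logarithm identifies $H_r\otimes D$ with $H_r\otimes V$ (\S3.1).

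\begin{theorem}[Comparison Theorem]\label{comp}
Assume $k=\mathbb F_q$. Let $T$ be a stable lattice in a de Rham representation $V$ of dimension $d$ with weights in $[0,h]$. After enlarging $E$, one can choose the logarithm and $r$ so that $\Lambda=\O_{H_r}\otimes T$ satisfies
\[
p^{c_1(d)}\Lambda\subset\O_{H_r}\cdot(D\cap\Lambda).
\]
\end{theorem}

Here is an outline of the proofs. In \S2 we study elements of $H_r$ that are almost Galois invariant. Ax's lemma moves such an element close to a power series in a Kummer variable. As $r$ is irrational, the terms of the series cannot cancel, and the Galois action can be estimated term by term. It follows that a wildly ramified character of finite order has no approximate period in $H_r$, however large its conductor. In \S3 we deduce that the eigenspaces of an abelian inertial type almost split $\Lambda$. Jordan's theorem makes the type abelian over an extension of bounded degree, and this is what removes $K'$. In \S4 we treat a single eigenspace. In \S5 we apply the results to the image of the group ring $\O_E[G_K]$, which turns them into statements about characters.

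The estimates of \S2 are in the tradition of Ax, Sen and Tate. The use of the Kummer tower together with one further element $\tau$ comes from \cite{L3,Ca}. Our bounds for lattices are analogous to those of Dwork and Robba \cite{DR} for $p$-adic differential equations at a generic point.

\begin{remark}
The logarithmic growth of $c$ in $h$, and of $c$ and $c_0$ in $e$, is optimal, and neither constant can be independent of $d$ (\S5.3). We have not optimized the dependence on $d$. For fixed $K'$ the constant of \cite{L2} does not involve $d$, so it also covers torsion representations whose lifts have unbounded rank. Our theorems do not cover those. We also make no claim about Hodge types.
\end{remark}

\begin{con}
The representation $\Q_p(-1)$ has Hodge--Tate weight $1$, and valuations satisfy $v(p)=1$. Let $C$ be the completion of $\overline K$, and let $K_0=W(\bar k)[1/p]$. We write open subgroups of $I_K$ as $G_M$, where $M\subset C$ is finite over $KK_0$, and put $e_M=e\,[I_K:G_M]$. We fix an embedding in $K_0$ of the maximal unramified subfield $E_0$ of $E$, and put $\E=E\otimes_{E_0}K_0$. We enlarge $E$ so that it contains the $\#G$-th roots of unity for each finite group $G=\rho_V(I_K)$ under consideration.
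\end{con}

\section{Almost Invariant Elements at a Gauss Point}
\subsection{Preliminaries}
Let $C^\flat$ be the tilt of $C$, with valuation $v^\flat$, and let $\varpi$ be a uniformizer of $E$. Put $\mathbf A=W(\O_{C^\flat})\otimes_{W(\bar k)}\O_{\E}$. Each element of $\mathbf A[1/p]$ is uniquely a sum $\sum_{i\gg-\infty}[z_i]\varpi^i$ with $z_i\in\O_{C^\flat}$. For $r>0$,
\[
v_r\Bigl(\sum[z_i]\varpi^i\Bigr)=\min_i\bigl(rv^\flat(z_i)+iv(\varpi)\bigr)
\]
is a valuation \cite[Ch.~1]{FF}. Let $B$ be the completion of $\mathbf A[1/p]$ for the family of all $v_r$. It is the ring $\widetilde{\mathbf B}^+_{\rm rig}\otimes_{K_0}\E$ of \cite{Be}. For $0\neq b\in B$, the function $r\mapsto v_r(b)$ is finite, concave and non-decreasing. On each compact interval it agrees with the function attached to some element of $\mathbf A[1/p]$.

Now let $r$ be irrational. Let $H=H_r$ be the completion of the fraction field of $\mathbf A$ for $v=v_r$. It contains $B$, and $I_K$ acts on it by $\E$-linear isometries. The minimum above is attained only once. Hence every $x\in H^\times$ has the form
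\begin{equation}\label{lead}
x=[z]\varpi^i(1+x'),\qquad z\in C^\flat,\quad v(x')>0.
\end{equation}
The value group is $\Q\oplus\Q r$. We call the component of a value in $\Q r$ its \emph{slope}, and we write $\sigma(x)$ for the slope of $v(x)$. For $0\neq b\in B$ we have $\sigma(b)=r\frac{d}{dr}v_r(b)$.

\begin{lemma}\label{teich}
If $z\in\O_{C^\flat}$ and $0<\beta=v^\flat(z-1)<\infty$, then
\[
v([z]-1)=\lambda(\beta):=\sum_{j\geq1}\min\{1,(p-1)p^{-j}r\beta\}.
\]
The function $\lambda$ is positive and increasing, and $\lambda(p\beta)\leq\lambda(\beta)+1$.
\end{lemma}
\begin{proof}
Let $\xi=\sum_{i=0}^{p-1}[z^{i/p}]=([z]-1)/([z^{1/p}]-1)$. It reduces to $(z^{1/p}-1)^{p-1}$ modulo $p$, and its image in $W(\bar k)$ is $p$. Thus $v(\xi)=\min\{1,(p-1)r\beta/p\}$. Repeat this for the $z^{1/p^j}$, and use $0\leq v([z^{1/p^j}]-1)\leq r\beta/p^j$.
\end{proof}

\subsection{Descent to the Kummer tower}
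Fix $M$ and a uniformizer $\pi$ of $M$. Let $u\in\O_{C^\flat}$ be a compatible system of $p$-power roots of $\pi$, and let $G_\infty\subset G_M$ be its stabilizer. Let $F\subset H$ be the set of convergent series
\[
y=\sum_{a\in\Z[1/p]}y_a[u]^a,\qquad y_a\in\E.
\]
The term of index $a$ has slope $ra/e_M$. So a nonzero series has a unique term of least valuation, its \emph{leading term}, and $F$ is a complete field.

\begin{lemma}\label{ax}
Let $x\in H$ satisfy $v(gx-x)\geq\theta$ for all $g\in G_\infty$. Then there exists $y\in F$ with $v(x-y)\geq\theta-2$.
\end{lemma}
\begin{proof}
The field $C^\flat$ is the completed algebraic closure of $\bar k((u))$, and its $G_\infty$-invariants form the completed perfection of $\bar k((u))$. Hence $\mathbf A^{G_\infty}\subset F$, and the elements of $\mathbf A$ with finite $G_\infty$-orbit are dense in $\mathbf A$. We may therefore assume that $x$ is a quotient of two such elements. Multiplying both by the other conjugates of the denominator makes the denominator invariant. Then $x$ is algebraic over $F$, and its conjugates over $F$ lie in its $G_\infty$-orbit. Ax's lemma \cite{Ax} gives $y\in F$ with $v(x-y)\geq\theta-p/(p-1)^2$.
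\end{proof}

We need one more element of $G_M$. The uniformizer $\pi$ is not a $p^2$-th power in $M(\mu_{p^\infty})$. Otherwise, by Kummer theory, it would be a root of unity times a $p^2$-th power in $M(\mu_{p^2})$, a field whose degree over $M$ divides $p(p-1)$. So the homomorphism $g\mapsto gu/u$ from $G_{M(\mu_{p^\infty})}$ to $\Z_p(1)$ has image containing $p\Z_p(1)$. Choose $\tau\in G_{M(\mu_{p^\infty})}$ such that $\epsilon=\tau u/u$ generates $p\Z_p(1)$. Then $\tau\epsilon=\epsilon$ and $v^\flat(\epsilon-1)=p^2/(p-1)$. For $0\neq a\in\Z[1/p]$, Lemma \ref{teich} gives
\[
\mu(a):=v([\epsilon]^a-1)=\sum_{i\leq v_p(a)+1}\min\{1,rp^i\}.
\]

\begin{lemma}\label{tau}
\begin{enumerate}
\item For $y\in F$ and $j\geq1$,
\[
v((\tau-1)^jy)=\min_{a\neq0}\bigl(v(y_a[u]^a)+j\mu(a)\bigr).
\]
\item If $\Delta\geq1$ and $0<|\sigma([u]^a)|\leq\Delta$, then $\mu(a)\leq\log_p(e_M\Delta)+4$.
\end{enumerate}
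\end{lemma}
\begin{proof}
We have $(\tau-1)^jy=\sum_{a\neq0}y_a[u]^a([\epsilon]^a-1)^j$. Let $i_0$ be the largest integer with $rp^{i_0}<1$, and put $m=\min\{v_p(a)+1,i_0\}$. The term of index $a$ has slope $r/e_M$ times
\[
a+je_Mp^{m+1}/(p-1).
\]
The $p$-adic valuation of this number is $v_p(a)$ if $v_p(a)<i_0$, and is at least $i_0$ otherwise. So the number determines $m$, and then $a$. The nonzero terms thus have distinct valuations, which proves (1).

For (2), note that $rp^{v_p(a)}\leq r|a|\leq e_M\Delta$. So at most $\log_p(e_M\Delta)+2$ terms of $\mu(a)$ equal $1$. The others have sum less than $2$.
\end{proof}

\subsection{Approximate periods of characters}
The first part of the next proposition involves neither the conductor of $\eta$ nor the slope of $x$. It is the source of the uniformity in our theorems.

\begin{prop}\label{char}
Let $\eta:G_M\to E^\times$ have finite order $m>1$. Suppose $x\in H^\times$ and $\delta\in\mathbb R$ satisfy $v(\eta(g)gx/x-1)\geq\delta$ for all $g\in G_M$.
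\begin{enumerate}
\item If $p\mid m$, then $\delta\leq\lceil\log_pe_M\rceil+6$.
\item If $p\nmid m$ and $|\sigma(x)|\leq\Delta$ with $\Delta\geq1$, then $\delta\leq\log_p(e_Mm\Delta)+6$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $\delta>2$. The hypothesis then persists when $\eta$ and $x$ are raised to the same power.

(1) Taking $(m/p)$-th powers, we may assume $m=p$. Let $M'/M$ be the extension cut out by $\eta$. We apply \S2.2 to $M'$, so that $\pi,u,F,\tau$ now refer to $M'$. Put $\theta=v(x)+\delta-2$. Lemma \ref{ax} gives $y\in F$ with $v(x-y)\geq\theta$. Then $v((\tau-1)y)\geq\theta$. By Lemma \ref{tau},
\[
v(y_a[u]^a)+\mu(a)\geq\theta\qquad\text{for all }a\neq0.
\]
Take $g\in G_M$ with $\eta(g)\neq1$, and put $z=gu/u$. Since $M'/M$ is totally ramified and Galois of degree $p$, we have $g\pi/\pi\equiv1\bmod\pi$. So with $s=\lceil\log_pe_M\rceil+3$,
\[
v^\flat(z-1)\geq1/(pe_M)\geq p^{-s}v^\flat(\epsilon-1).
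\]
Lemma \ref{teich} gives $v([z]^a-1)\geq\mu(a)-s$. Hence $v(gy-y)\geq\theta-s$, and so $v(gx/x-1)\geq\delta-2-s$. Comparing with the hypothesis, we get $\delta-2-s\leq v(\eta(g)-1)=1/(p-1)\leq1$.

(2) Suppose $\sigma(x)=0$. Then $z$ in \eqref{lead} is a unit, so $v^\flat(gz/z-1)>0$ and $v(gx/x-1)>0$ for $g\in G_M$. This forces $v(\eta(g)-1)>0$, hence $\eta=1$, a contradiction. Thus $0<|\sigma(x^m)|\leq m\Delta$.

Lemma \ref{ax} gives $y\in F$ with $v(x^m-y)\geq v(x^m)+\delta-2$. Then $v(y)=v(x^m)$. If $a$ is the index of the leading term of $y$, Lemma \ref{tau} gives
\[
\delta-2\leq v((\tau-1)y)-v(y)\leq\mu(a)\leq\log_p(e_Mm\Delta)+4.\qedhere
\]
\end{proof}

\begin{prop}\label{const}
Let $d\geq1$ and $\Delta\geq1$. Let $x\in H$ satisfy $v((\tau-1)^dx)\geq\theta$ and $v(gx-x)\geq\theta$ for all $g\in G_\infty$. Suppose $|\sigma(x-\alpha)|\leq\Delta$ for every $\alpha\in\E$ with $v(x-\alpha)<\theta$. Then there exists $\alpha\in\E$ with
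\[
v(x-\alpha)\geq\theta-d(\log_p(e_M\Delta)+6).
\]
\end{prop}
\begin{proof}
Take $y$ as in Lemma \ref{ax} and let $\alpha=y_0$. We may assume $v(x-\alpha)<\theta-2$. Then $v(y-\alpha)=v(x-\alpha)$. The leading term of $y-\alpha$ has index $a\neq0$ and slope at most $\Delta$ in absolute value. By Lemma \ref{tau}(1),
\[
\theta-2\leq v((\tau-1)^dy)\leq v(x-\alpha)+d\mu(a).
\]
Now apply Lemma \ref{tau}(2).
\end{proof}

\section{The Splitting Lemma}
\subsection{Periods at a Gauss point}
Let $V$ be de Rham of dimension $d$ with weights in $[0,h]$, $h\geq1$, and let $T\subset V$ be a stable lattice. Choose a nonzero non-unit $u\in\O_{C^\flat}$ and put $\ell=\log[u]$. The polynomial ring $B[\ell]$ carries the usual Galois action and the operator $N=-d/d\ell$. It also carries the $E$-linear Frobenius $\Phi=\varphi^f$, where $f=[E_0:\Q_p]$, and $\Phi\ell=p^f\ell$. Let $t\in B$ be Fontaine's period of $\Z_p(1)$. Put
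\[
D=\bigcup_M(B[\ell]\otimes_EV)^{G_M}.
\]
We use the following facts from \cite{Be,Fo}. The $\E$-space $D$ has dimension $d$, and
\[
B[\ell][1/t]\otimes_{\E}D=B[\ell][1/t]\otimes_EV.
\]
The group $I_K$ acts linearly on $D$ through a finite quotient and commutes with the nilpotent operator $N$. This action is $\rho=\rho_V$. By weak admissibility, $v(\det\Phi|_D)\leq fdh$.

Suppose $k$ is finite and $w\in W_K^+$ induces $x\mapsto x^{p^{-s}}$ on $\bar k$. Then $w\varphi^s$ is $K_0$-linear on the period rings, so it extends $\E$-linearly to $B[\ell]$. Let $\tilde w$ denote this map, and also its tensor product with the action of $w$ on $V$. By definition $\rho(w)=\tilde w|_D$. For arbitrary $k$ and $w\in I_K$ we put $s=0$ and $\tilde w=w$. In both cases
\begin{equation}\label{grow}
v_r(\tilde wb)=v_{p^sr}(b)\geq v_r(b)\quad(b\in B),\qquad\tilde w\ell=p^s\ell+b_w\ \text{ with }b_w\in B.
\end{equation}

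Let $\iota:D\to B\otimes V$ be evaluation at $\ell=0$. It commutes with $\Phi$ and identifies $H\otimes_{\E}D$ with $V_H=H\otimes_EV$. Let $U_w$ be the $H$-linear endomorphism of $V_H$ such that $U_w(\iota x)=\tilde w(\iota x)$ for $x\in D$. Apply $\tilde w$ to Taylor's formula $x=\sum_j(-\ell)^j\iota(N^jx)/j!$ and set $\ell=0$. This gives
\begin{equation}\label{U}
U_w=\rho(w)\exp(b_wN).
\end{equation}
From now on we regard $D$ as a subspace of $V_H$ by means of $\iota$. The semi-linear action of $g\in I_K$ on $V_H$ agrees with $U_g$ on $D$. So if $D'\subset D$ is stable under $N$ and $\rho(G_M)$, then $HD'$ is $G_M$-stable, and $gx\equiv\rho(g)x$ modulo $H\cdot ND'$ for $x\in D'$ and $g\in G_M$.

Put $\Lambda=\O_H\otimes T$. For $x$ in $V_H$, or in one of its exterior powers, let $\nu(x)=\nu_r(x)$ be the least valuation of a coordinate of $x$ in a basis coming from $T$. This function is $I_K$-invariant. As $\O_H$ is a valuation ring, $\Lambda$ meets each subspace $X\subset V_H$ in a direct summand. So the maximum of $\nu$ on a coset $x+X$ is attained, and
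\begin{equation}\label{quot}
\max_{x'\in X}\nu(x+x')=\nu(\omega\wedge x)-\nu(\omega),
\end{equation}
where $\omega$ spans the top exterior power of $X$.

The bound $h$ enters only through the next lemma.

\begin{lemma}\label{slope}
Put $\Delta=2^ddh$. There exists an irrational $r>0$ such that, for all $j$ and all nonzero $x\in\bigwedge^jD$, the slope of $\nu_r(x)$ lies in $[0,\Delta]$.
\end{lemma}
\begin{proof}
Each $\nu_r$ is an additive norm on the $\E$-space $\bigwedge^jD$. It induces a norm on the determinant of this space. Evaluate that norm on a fixed generator, and let $\vol(r)$ be the sum of the values over $j$. Since $\nu_{p^fr}(x)=\nu_r(\Phi x)$,
\[
\vol(p^fr)-\vol(r)=2^{d-1}v(\det\Phi|_D)\leq f\Delta/2.
\]
Hence there is an irrational $r$ with $\vol(r)-\vol(r/p)\leq\Delta/2$.

Over the complete discretely valued field $\E$, the norms $\nu_r$ and $\nu_{r/p}$ have a common orthogonal basis. Also $\nu_r\geq\nu_{r/p}$. It follows that $0\leq\nu_r(x)-\nu_{r/p}(x)\leq\Delta/2$ for every nonzero $x$. Since $\nu_r(x)$ is concave and non-decreasing in $r$, we get $0\leq(1-1/p)\,r\frac{d}{dr}\nu_r(x)\leq\Delta/2$.
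\end{proof}

\subsection{Application to lattices}

\begin{theorem}[Splitting Lemma]\label{split}
Let $D',D''\subset D$ be subspaces stable under $N$ and $\rho(G_M)$, on each of which $\rho|_{G_M}$ is a sum of characters. Let $\kappa\geq\lceil\log_pe_M\rceil+6$ be an integer. Suppose that, whenever $\eta'$ occurs in $D'$ and $\eta''$ in $D''$, the order $m$ of $\eta'/\eta''$ satisfies one of the following:
\begin{enumerate}
\item $p\mid m$;
\item $m>1$, $r$ is as in Lemma \ref{slope}, and $\kappa\geq\log_p(e_Mm\Delta)+6$.
\end{enumerate}
Then the projection $HD'\oplus HD''\to HD'$ lowers $\nu$ by at most $(d-1)\kappa$.
\end{theorem}
\begin{proof}
Since $N$ commutes with $\rho(G_M)$, we can choose bases $(e'_i)$ of $D'$ and $(e''_j)$ of $D''$ consisting of eigenvectors, such that the associated flags $(D'_i)$ and $(D''_j)$ are $N$-stable. Put $X_{ij}=H(D'_i\oplus D''_j)$ and $\Lambda_{ij}=\Lambda\cap X_{ij}$.

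Fix $i,j\geq1$ and consider the plane $Q=X_{ij}/X_{i-1,j-1}$ with its quotient norm $\bar\nu$. It has the basis $e'=e'_i$, $e''=e''_j$, on which $G_M$ acts by characters $\eta'$, $\eta''$. We claim that the projection of $Q$ onto $He'$ along $He''$ lowers $\bar\nu$ by at most $\kappa$.

Choose $x\in H$ such that $z=e''+xe'$ has $\bar\nu(z)$ maximal. Then $e',z$ is an orthogonal basis of $Q$. So it suffices to show that $\delta=\bar\nu(z)-\bar\nu(xe')$ is at most $\kappa$. We may assume $\delta>0$. With $\eta=\eta'/\eta''$ we have
\[
\eta''(g)^{-1}gz-z=(\eta(g)gx-x)e'.
\]
Hence $v(\eta(g)gx/x-1)\geq\delta$ for $g\in G_M$. If $p\mid m$, the claim follows from Proposition \ref{char}(1). Otherwise, note that $\bar\nu(e'')=\bar\nu(xe')$ because $\delta>0$. Let $\omega$ span the top exterior power of $D'_{i-1}\oplus D''_{j-1}$. By \eqref{quot},
\[
v(x)=\nu(\omega\wedge e'')-\nu(\omega\wedge e').
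\]
So $|\sigma(x)|\leq\Delta$ by Lemma \ref{slope}, and the claim follows from Proposition \ref{char}(2).

Now let $y\in\Lambda_{ij}$. By the claim, $p^\kappa$ times the $e'$-component of $y$ in $Q$ is the image of some $y'\in\Lambda_{ij}$. Then $y'\in\Lambda_{i,j-1}$ and $p^\kappa y-y'\in\Lambda_{i-1,j}$. Thus
\[
p^\kappa\Lambda_{ij}\subset\Lambda_{i,j-1}+\Lambda_{i-1,j}.
\]
By induction, $p^{(i+j-1)\kappa}\Lambda_{ij}\subset\Lambda_{i0}+\Lambda_{0j}$. Take $i=\dim D'$ and $j=\dim D''$.
\end{proof}

\section{Proof of the Comparison Theorem}
\subsection{Reduction to an abelian type}

\begin{lemma}\label{jordan}
Let $V$ be de Rham of dimension $d$ and let $G=\rho_V(I_K)$.
\begin{enumerate}
\item $G$ has an abelian normal subgroup of index at most $9^d$.
\item If $k=\mathbb F_q$, the prime-to-$p$ part of $\#G$ is at most $q^d$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G$ is solvable. By Dornhoff's form of Jordan's theorem \cite{Do}, a finite solvable subgroup of $\mathrm{GL}_d$ in characteristic $0$ has an abelian normal subgroup of index at most $2^{4d/3-1}3^{10d/9-1/3}<9^d$. This gives (1).

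For (2), let $\gamma$ generate a complement to the normal $p$-subgroup $\rho(P_K)$. Conjugation by arithmetic Frobenius sends $\gamma$ to an element of the same order that is congruent to $\gamma^q$ modulo $\rho(P_K)$. By the Schur--Zassenhaus theorem, this element is conjugate to $\gamma^q$. So $x\mapsto x^q$ permutes the eigenvalues of $\gamma$. If the orbits have sizes $d_i$, the order of $\gamma$ divides $\prod(q^{d_i}-1)$.
\end{proof}

\subsection{Proof of Theorem \ref{comp}}
Let $G_M\subset I_K$ be the preimage of the subgroup in Lemma \ref{jordan}(1). Take $u,G_\infty,\tau$ as in \S2.2, use this $u$ to define $\ell$, and then choose $r$ by Lemma \ref{slope}. Put $\kappa=\lceil\log_p((36q)^deh)\rceil+6$. Since $e_M\leq9^de$ and $\Delta\leq4^dh$, we have $\kappa\geq\log_p(e_Mq^d\Delta)+6$.

Write $D=\bigoplus D_\eta$, where $\eta$ runs over characters of $G_M$. Lemma \ref{jordan}(2) and the Splitting Lemma give
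\begin{equation}\label{blocks}
p^{(d-1)\kappa}\Lambda\subset\bigoplus_\eta(\Lambda\cap HD_\eta).
\end{equation}

Fix $\eta$, and twist the action of $G_M$ on $HD_\eta$ by $\eta^{-1}$. The twisted action still preserves $\nu$. We have $b_g=0$ for $g\in G_\infty$, and $b_\tau=\log[\epsilon]$ is fixed by $\tau$. By \eqref{U}, $G_\infty$ therefore fixes $D_\eta$, and $(\tau-1)^d$ kills $D_\eta$.

Choose a basis $e_1,\dots,e_m$ of $D_\eta$ whose flag $(D_i)$ is $N$-stable. Let $\nu^{(i)}$ be the quotient norm on $HD_\eta/HD_i$, so that $\nu^{(0)}=\nu$. Note that $G_M$ fixes $e_i$ modulo $HD_{i-1}$.

\begin{lemma}\label{step}
For $i\geq1$ and $z\in D_\eta\setminus D_i$, there exists $\alpha\in\E$ with
\[
\nu^{(i-1)}(z+\alpha e_i)\geq\nu^{(i)}(z)-d\kappa.
\]
\end{lemma}
\begin{proof}
Choose $x\in H$ with $\nu^{(i-1)}(z+xe_i)=\nu^{(i)}(z)$, and put $\theta=\nu^{(i)}(z)-\nu^{(i-1)}(e_i)$. Apply $g-1$ (for $g\in G_\infty$) and $(\tau-1)^d$ to $z+xe_i$. This shows that $v(gx-x)\geq\theta$ and $v((\tau-1)^dx)\geq\theta$.

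If $\alpha\in\E$ and $v(x-\alpha)<\theta$, then
\[
v(x-\alpha)=\nu^{(i-1)}(z+\alpha e_i)-\nu^{(i-1)}(e_i).
\]
By \eqref{quot} and Lemma \ref{slope}, the slope of this value lies in $[-\Delta,\Delta]$. So Proposition \ref{const} gives $\alpha\in\E$ with $v(x-\alpha)\geq\theta-d\kappa$, and this $\alpha$ has the required property.
\end{proof}

Apply Lemma \ref{step} to $e_j$ successively for $i=j-1,\dots,1$. This changes $e_j$ by an element of $D_{j-1}$ and achieves
\[
\nu(e_j)\geq\nu^{(j-1)}(e_j)-(j-1)d\kappa.
\]
Rescale $e_j$ by an element of $\E^\times$ so that $0\leq\nu(e_j)<1$. Then $e_j\in D\cap\Lambda$, and by \eqref{quot},
\[
\nu(e_1\wedge\dots\wedge e_m)=\sum_j\nu^{(j-1)}(e_j)\leq d+\tfrac12d^2(d-1)\kappa=:c'.
\]
Hence the $\O_H$-span of the $e_j$ contains $p^{c'}(\Lambda\cap HD_\eta)$. Finally, $(d-1)\kappa+c'\leq d^3\kappa=c_1(d)$, so \eqref{blocks} proves Theorem \ref{comp}. \qed

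\section{Congruences of Characters}
\subsection{Proof of the Main Theorem}
Let $V_1,V_2$ be de Rham of dimension at most $d$, with weights in $[0,h]$ and with characters congruent modulo $p^n$. Let $T$ be the image of $\O_E[G_K]$ in $\End(V_1)\times\End(V_2)$, with $G_K$ acting by left multiplication. Then $V=T[1/p]$ has dimension at most $2d^2$. It embeds in a sum of copies of $V_1$ and $V_2$, so it is de Rham with weights in $[0,h]$. We keep the notation $D,\Lambda,\nu$ for this $V$, and we use the same $\ell$ and $r$ for $V$, $V_1$ and $V_2$.

\begin{lemma}\label{ring}
Let $U$ be an $H$-linear endomorphism defined on each of $V_H$, $V_{1,H}$ and $V_{2,H}$, commuting with all $G_K$-morphisms $V\to V_i$. If $p^\delta U\Lambda\subset\Lambda$, then
\[
\tr(U|V_{1,H})\equiv\tr(U|V_{2,H})\bmod p^{n-\delta}\O_H.
\]
\end{lemma}
\begin{proof}
For $x\in V_i$, the map $a\mapsto ax$ is a $G_K$-morphism $V\to V_i$. Hence $Ux=U(1)x$. But $p^\delta U(1)$ lies in $\Lambda$, so it is an $\O_H$-linear combination of images of elements of $G_K$. Now take traces.
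\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\ell$ and $r$ by applying the Comparison Theorem to $T$. Let $w\in W_K^+$. By \eqref{grow}, $\tilde w$ does not lower $\nu$ on $B\otimes V$. Thus $U_w(D\cap\Lambda)\subset\Lambda$, and the Comparison Theorem gives $p^cU_w\Lambda\subset\Lambda$. The operator $U_w$ is functorial in the representation, so Lemma \ref{ring} applies with $\delta=c$.

Conjugation by $\rho(w)$ multiplies $N$ by a scalar, so $\rho(w)N^j$ is nilpotent for $j\geq1$. By \eqref{U}, $\tr(U_w|V_{i,H})=\tr\rho_{V_i}(w)$. This proves the congruence.

Now suppose $p^{n-c}>2d$. For $g\in I_K$, put $\alpha(g)=\tr\rho_{V_1}(g)-\tr\rho_{V_2}(g)$. This is a cyclotomic integer. Its conjugates have the form $\alpha(g^j)$, and they are all divisible by $p^{n-c}$. So $\alpha(g)/p^{n-c}$ is an algebraic integer whose complex absolute values are all less than $1$. Hence $\alpha(g)=0$, and the inertial types agree.
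\end{proof}

\subsection{Proof of Theorem \ref{wild}}
Replace $K$ by $KK_0$, so that $G_K=I_K$. Twist $V_1$ and $V_2$ by the same power of the cyclotomic character to make their weights non-negative. Define $T$ and $V$ as in \S5.1, and choose any $\ell$ and any irrational $r$. We will use only case (1) of the Splitting Lemma, with $\kappa=\lceil\log_p(81^de)\rceil+6$.

Let $G$ be the image of $I_K$ under $\rho_{V_1}\oplus\rho_{V_2}$. The representation $\rho_V$ factors through $G$. By Lemma \ref{jordan}, $G$ has an abelian normal subgroup $A$ of index at most $81^d$. Fix $g$ in the image of $P_K$. Write $D=D'\oplus D''$, where $D'$ is the sum of the $A$-eigenspaces whose characters are fixed by $g$, and $D''$ is the sum of the others.

The prime-to-$p$ part of $A$ is normal in $G$, so it commutes with the normal $p$-subgroup containing $g$. Therefore $g$ fixes every character of $A$ of order prime to $p$. So the ratio of a character in $D'$ and a character in $D''$ has order divisible by $p$. By the Splitting Lemma, the projection $V_H\to HD'$ lowers $\nu$ by at most $(2d^2-1)\kappa$.

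On $D'$ the group $A\langle g\rangle$ acts through an abelian quotient, because $g$ preserves each $A$-eigenspace there. The element $g$ has $p$-power order. So if two characters of $A\langle g\rangle$ differ at $g$, their ratio has order divisible by $p$. Apply the Splitting Lemma to the preimage of $A\langle g\rangle$. It shows that the projection of $HD'$ onto the $\zeta$-eigenspace of the linear operator $g$ also lowers $\nu$ by at most $(2d^2-1)\kappa$.

Let $U$ be the composite of the two projections. It is given by an element of $\E[G]$, so it also acts on the $V_{i,H}$, functorially. Its trace on $V_{i,H}$ is an integer $m_i(\zeta)\in[0,d]$. Since $c_0=4d^2\kappa$, Lemma \ref{ring} gives $m_1(\zeta)\equiv m_2(\zeta)\bmod p^{2\kappa}$. As $p^{2\kappa}>d$, these integers are equal.

The $A$-eigenspaces that $g$ moves contribute nothing to its trace. Hence $\tr\rho_{V_i}(g)=\sum_\zeta m_i(\zeta)\zeta$, which is independent of $i$. \qed

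\subsection{Lower bounds for the constants}

\begin{example}
Let $p$ be odd and $K=\Q_p$. Let $\chi$ be the cyclotomic character and $\omega$ its Teichm\"uller part. The character $(\omega\chi^{-1})^{p^{n-1}}$ is trivial modulo $p^n$ and has weight $h=p^{n-1}$. Its inertial type $\omega$ is not trivial modulo $p$. So any valid constant in Theorem \ref{main} is at least $\log_ph+1$. This also shows that Theorem \ref{wild} fails if $P_K$ is replaced by $I_K$.
\end{example}

\begin{example}
Let $E=\Q_p(\mu_p)$, and let $\chi_E:G_E\to\O_E^\times$ be a Lubin--Tate character. Write $\O_E^\times=\mu(E)\times U$ with $U$ torsion free, and let $\eta$ be the $\mu(E)$-component of $\chi_E$. Then $\psi=\eta\chi_E^{-1}$ takes values in $U$, has weights in $\{0,1\}$, and has inertial type $\eta$. Let $K/E$ be the extension cut out by $\psi$ modulo $p^n$, so that $e\leq(p-1)p^{n(p-1)}$. Since $\chi_E(I_E)=\O_E^\times$, we have $\eta(I_K)=\mu(E)$. Thus $\psi|_{G_K}$ is trivial modulo $p^n$, but its type is wildly ramified. So $c$ and $c_0$ must grow at least like a multiple of $\log e$.

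Now induce $\psi|_{G_K}$ and the trivial character from $K$ to $\Q_p$. The two representations are congruent modulo $p^n$ and have weights in $\{0,1\}$. Wild inertia has no invariants in the type of the first, and has nonzero invariants in the type of the second. So the constants must depend on $d$, even over $\Q_p$ with $h=1$.
\end{example}

\section{Applications to Modular Forms and Abelian Varieties}
\subsection{Proof of Theorem \ref{forms}}
By the Chebotarev density theorem, the $p$-adic Galois representations of $f$ and $f'$ have characters congruent modulo $p^{304}$. Their restrictions to $G_{\Q_p}$ are de Rham. By Saito \cite{Sa}, their inertial types are the restrictions to inertia of the Langlands parameters at $p$. For $d=2$ and $e=1$ we have
\[
c_0=16(\lceil\log_p6561\rceil+6)\leq304.
\]
So Theorem \ref{wild} applies. \qed

\begin{remark}
In particular, a newform with nonzero Swan conductor at $p$ is not congruent modulo $p^{304}$ to any eigenform of level prime to $p$, in any weight. By contrast, one can remove $p$ from the level modulo $p^n$ if one allows divided congruences in place of eigenforms of characteristic $0$; see \cite{CKW}.
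\end{remark}

\subsection{Proof of Theorem \ref{av}}
We use the following facts from \cite[Exp.~IX]{SGA} and \cite{No}. The Weil--Deligne representations attached to $H^1(A_{\overline K},\Q_l)$ have the same character for all $l$, including $l=p$. This character takes integer values on $W_K^+$, bounded by $2gq^j$ on elements of degree $j$. For $l\neq p$ the Weil--Deligne representation is Frobenius-semisimple and pure of weight $1$. It is therefore determined by its character \cite[Lemma 1.4]{TY}.

Apply the Main Theorem to the $p$-adic $H^1$ of $A$ and of $A'$, with $d=2g$ and $h=1$. Let $\mathrm{Fr}$ be a lift of geometric Frobenius and let $\gamma\in I_K$. Let $\alpha_j$ be the difference of the two characters at $\gamma\,\mathrm{Fr}^j$. For $0\leq j<4g$, the integer $\alpha_j$ is divisible by $p^{n-c}\geq4gq^{4g}$, while $|\alpha_j|\leq4gq^j$. So $\alpha_j=0$ in this range.

By the Cayley--Hamilton theorem for the invertible operator $\mathrm{Fr}$ on the sum of the two representations, $(\alpha_j)_{j\in\Z}$ satisfies a reversible linear recurrence of order $4g$. Hence $\alpha_j=0$ for all $j$. The two Weil--Deligne representations are thus isomorphic for each $l\neq p$, and so $V_l(A)\simeq V_l(A')$. \qed

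\begin{thebibliography}{99}
\bibitem{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970).
\bibitem{Be} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
\bibitem{BC} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem{Bo} M. Bondarko, \emph{The generic fibre of finite group schemes; a ``finite wild'' criterion for good reduction of Abelian varieties}, Izv. Math. 70 (2006).
\bibitem{Ca} X. Caruso, \emph{Repr\'esentations galoisiennes $p$-adiques et $(\varphi,\tau)$-modules}, Duke Math. J. 162 (2013).
\bibitem{CKW} I. Chen, I. Kiming and G. Wiese, \emph{On modular Galois representations modulo prime powers}, arXiv:1105.1918.
\bibitem{Do} L. Dornhoff, \emph{Jordan's theorem for solvable groups}, Proc. Amer. Math. Soc. 24 (1970).
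\bibitem{DR} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).
\bibitem{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem{Fo} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques semi-stables} and \emph{Repr\'esentations $\ell$-adiques potentiellement semi-stables}, Ast\'erisque 223 (1994).
\bibitem{SGA} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. 288 (1972).
\bibitem{L1} T. Liu, \emph{Potentially good reduction of Barsotti--Tate groups}, J. Number Theory 126 (2007).
\bibitem{L3} T. Liu, \emph{A note on lattices in semi-stable representations}, Math. Ann. 346 (2010).
\bibitem{L2} T. Liu, \emph{Lattices in filtered $(\varphi,N)$-modules}, J. Inst. Math. Jussieu 11 (2012).
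\bibitem{Mo} Y. S. Moon, \emph{Potentially semi-stable deformations of specified Hodge--Tate type and Galois type}, arXiv:1609.08570.
\bibitem{No} R. Noot, \emph{The $p$-adic representation of the Weil--Deligne group associated to an abelian variety}, J. Number Theory 172 (2017).
\bibitem{Sa} T. Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. 129 (1997).
\bibitem{TY} R. Taylor and T. Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).
\end{thebibliography}
\end{document}
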